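\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\bW}{\mathbb W}
\newcommand{\bT}{\mathbb T}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}
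\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)},itemsep=3pt}

\title{Uniqueness of tangent flows for the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite-time solution of the K\"ahler-Ricci flow on a compact K\"ahler manifold has a unique tangent flow at every point of the singular time. The tangent shrinker is obtained from the germ of the limiting contraction by the two-step degeneration predicted by Sun and Zhang. In particular, it does not depend on the initial metric. The shrinker may be singular and noncompact, and no assumption on curvature, volume or projectivity is made.
\end{abstract}
\maketitle

\section{Introduction}

Jian and Song \cite{JS1,JS2} recently proved that the parabolic rescalings of a compact K\"ahler-Ricci flow at a finite singular time subconverge to shrinking solitons on normal varieties. This paper shows that the limit does not depend on the subsequence, and determines it algebraically.

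Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$, and let
\begin{equation}\label{eq:flow}
\partial_t\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,\qquad 0\le t<T<\infty,
\end{equation}
be a maximal solution, with Riemannian metrics $g(t)$. As recalled in \cite{JS2}, a theorem of Hacon and Xie provides a contraction $\Phi:X\to Y$ onto a normal K\"ahler space $(Y,\theta_Y)$ such that $\Phi^*[\theta_Y]$ is the limiting class. The bundle $-K_X$ is $\Phi$-ample.

Fix $p\in X$. By \cite[Theorem~1.3]{JS2}, every sequence of times tending to $T$ has a subsequence along which $(X,(T-t)^{-1}g(t),p)$ converges to a singular K\"ahler-Ricci shrinker $(Z,\omega_Z,f)$. We call it a \emph{tangent shrinker} at $p$. The self-similar flow that it generates is the tangent flow of Bamler \cite{BamS}. Hallgren and Zhang \cite{HZ} proved that $Z$, with the soliton field $\xi=\nabla^{1,0}f$, is a polarized Fano fibration. Following Sun and Zhang \cite[Conjectures~6.4 and 6.8]{SZ}, Jian and Song proposed the following.

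\begin{conjecture}[{\cite[Conjecture~1.3]{JS2}}]\label{conj}
As $t\to T$, the whole family $(X,(T-t)^{-1}g(t),p)$ has a pointed Gromov-Hausdorff limit, and this shrinker is the optimal degeneration of the germ of $\Phi$ over $\Phi(p)$.
\end{conjecture}

When $Y$ is a point, the uniqueness of the shrinker and its algebraic description are due to Chen, Sun and Wang \cite{CSW}, Dervan and Sz\'ekelyhidi \cite{DeSz}, and Han and Li \cite{HL}. On surfaces the tangent flows are classified; see \cite{CCHZ,XZ} and the references there. Chen, Hallgren and Lavoyer \cite{CHL} proved uniqueness when the flow is holomorphically approximated by a smooth asymptotically conical shrinker, and Fano bundles are studied in \cite{JSB}. On the algebraic side, Han, Miao, Qi, Wang and Zhang \cite{HMQWZ} constructed the two-step degeneration of an algebraic Fano fibration germ.

\subsection{Uniqueness of the tangent flow}
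An \emph{isomorphism} of shrinkers is a biholomorphic isometry which preserves the potentials.

\begin{theorem}\label{thm:unique}
For every flow \eqref{eq:flow} and every $y\in Y$, there is a shrinker $(Z,\omega_Z,f)$ such that the following hold for all $p\in\Phi^{-1}(y)$.
\begin{enumerate}
\item Every tangent shrinker at $p$ is isomorphic to $(Z,\omega_Z,f)$.
\item There are points $p_t$ in the compact zero set of $\xi$ such that the pointed Gromov-Hausdorff distance between $(X,(T-t)^{-1}g(t),p)$ and $(Z,p_t)$ tends to zero as $t\to T$.
\end{enumerate}
\end{theorem}

\subsection{The optimal degeneration}
Let $F=\Phi^{-1}(y)$, let $\cR_m$ be the space of germs along $F$ of holomorphic sections of $-mK_X$, and put $\cR=\bigoplus_{m\ge0}\cR_m$. A \emph{valuation over $y$} is a real valuation of the function field of $\Proj\cR$ which is trivial on $\mathbb C$ and centered in $F$. Let $A(v)$ denote its log discrepancy. The weighted volume of Sun and Zhang is
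\[
\bW(v)=e^{A(v)}\limsup_{m\to\infty}\frac1{m^n}\sum_{a\in\mathbb R}e^{-a/m}\dim\gr_v^a\cR_m ,
\]
with $\bW(v)=\infty$ if $A(v)=\infty$. Let $\mathcal N_y$ be the limit at scale zero of the Nash entropy based at $(y,T)$.

\begin{theorem}\label{thm:optimal}
In the setting of Theorem~\ref{thm:unique}:
\begin{enumerate}
\item The function $\bW$ has a unique minimizer $v_*$, and $\bW(v_*)=e^{n+\mathcal N_y}$.
\item The ring $\gr_{v_*}\cR$ is finitely generated, and $X_*=\Proj\gr_{v_*}\cR$ is a K-semistable polarized Fano fibration.
\item The pair $(Z,\xi)$ is the unique K-polystable special degeneration of $X_*$.
\end{enumerate}
Moreover, $(Z,\omega_Z,f)$ depends only on the complex analytic germ of $X$ along $F$.
\end{theorem}

These theorems prove the assertions of Conjecture~\ref{conj} about the shrinker. They fall short of its literal statement in one respect: we do not prove in general that the marked points $p_t$ converge modulo isometries. The whole family does converge after the base point is moved by $O(\sqrt{T-t})$. It converges with the fixed base point $p$ if the zero set of $\xi$ meets only countably many orbits of the isometry group of $Z$, because the set of pointed limits is connected.

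\subsection{Singular shrinkers}
The proofs require the following result.

\begin{theorem}\label{thm:shrinker}
Let $(Z,\omega_Z,f)$ be a tangent shrinker. Then $\Aut(Z,\xi)$ is reductive and $(Z,\xi)$ is K-polystable. Two tangent shrinkers, possibly of different flows, are isomorphic whenever the underlying pairs $(Z,\xi)$ are isomorphic.
\end{theorem}

For compact shrinkers, see Berman and Witt Nystr\"om \cite{BWN}. For smooth noncompact shrinkers these statements were proved by Esparza and Zhang \cite{EZ}; see also Conlon and Deruelle \cite{CD}. Here singularities and noncompactness occur together.

Our overall scheme is that of Donaldson and Sun \cite{DS} for K\"ahler-Einstein tangent cones, adapted to the Fano flow in \cite{CSW}. The three-circle argument, the graded ring and the use of the Hilbert scheme come from there. Theorem~\ref{thm:shrinker} follows the convexity method of Berndtsson \cite{Bo} and Berman \cite{Berman}, with a minimization over an orbit as in Bando and Mabuchi \cite{BM}. The passage from a stability inequality to minimality is modeled on \cite{HL,BLXZ}.

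Three further points make the scheme work here. We treat the equality case of Berndtsson's theorem by a variation supported in the regular set, so that no metric asymptotics are needed. We correct the local Ricci potential of \cite{JS2} by a nowhere vanishing peak function, which lets us transplant sections from $Z$ to the flow. Finally, we show that there are only countably many tangent shrinkers, which avoids any uniform bound for the degrees of generators.

\medskip
Section~\ref{sec:background} lists the results that we use. Sections~\ref{sec:bergman} and \ref{sec:stability} concern a single shrinker and prove Theorem~\ref{thm:shrinker}. Sections~\ref{sec:sections} and \ref{sec:valuation} construct the valuation of the flow. Theorems~\ref{thm:unique} and \ref{thm:optimal} are proved in Sections~\ref{sec:unique} and \ref{sec:optimal}.

\section{Background}\label{sec:background}

We normalize $T=1$. As in \cite{JS2}, $g=2\omega(\cdot,J\cdot)$, $\Delta=\operatorname{tr}_\omega\ddbar$ and $\square=\partial_t-\Delta$. We fix $y$, the fibre $F$ and $p\in F$, and write $\mathfrak m$ for the maximal ideal of $\cR_0=\mathcal O_{Y,y}$.

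\subsection{The flow}
By \cite[Propositions~2.1, 3.1, 4.1 and Lemmas~4.1, 4.2]{JS2},
\begin{gather}
-\Lambda\le R\le\frac{\Lambda}{1-t},\qquad
C^{-1}\Phi^*\theta_Y\le\omega(t)\le C(1-t)^{-C}\omega_0,\label{eq:basic}\\
\operatorname{Diam}_{d_t}F\le C_0\sqrt{1-t},\qquad d_s\le d_t+C_0\sqrt{t-s},\label{eq:dist}\\
\int_Xd_s(x,\cdot)\,d\nu_{x,t;s}\le C_0\sqrt{t-s}\label{eq:moment}
\end{gather}
for $s<t<1$, where $\nu_{x,t;s}$ is the conjugate heat kernel measure. Let $D$ be the preimage of a small Stein neighborhood of $y$. Adding a potential of $\Phi^*\theta_Y$ to the function $U$ of \cite[Proposition~2.1]{JS2} gives a function $\psi$ on $D\times[0,1)$ with
\begin{equation}\label{eq:psi}
\ddbar\psi=\omega-(1-t)\Ric(\omega),\qquad \partial_t\psi=\Delta\psi=n-(1-t)R .
\end{equation}

The kernels with poles $(p,t)$ converge as $t\to1$ to a conjugate heat flow. It depends only on $y$, by \eqref{eq:dist}, \eqref{eq:moment} and the monotonicity of the Wasserstein distance. Its Nash entropy tends to $\mathcal N_y$. Put $\bW_y=e^{n+\mathcal N_y}$.

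A small constant $\kappa\in(0,1)$ will be chosen in Section~\ref{sec:valuation}. Fix decreasing scales $\tau_j$ with $\tau_{j+1}/\tau_j\to\kappa$. Any two sequences of scales tending to zero have subsequences contained in one such sequence. Set
\[
g_j=\tau_j^{-1}g(1-\tau_j),\qquad B_j(r)=B_{g_j}(p,r),\qquad w_j=\tau_j^{-1}\psi(\cdot,1-\tau_j),
\]
and write the conjugate heat flow at time $1-\tau_j$ as $\nu_j=\bW_y^{-1}(4\pi)^{-n}e^{-f_j}dV_{g_j}$. By \eqref{eq:dist},
\begin{equation}\label{eq:nested}
B_{j+l}(r)\subset B_j\bigl(r\sqrt{\tau_{j+l}/\tau_j}+C_0\bigr)\qquad(l\ge0).
\end{equation}
By \eqref{eq:basic}, $\Phi(B_j(r))$ has diameter $O(r\sqrt{\tau_j})$ in an ambient chart. In particular, $B_j(r)\subset D$ for large $j$. The metrics $g_j$ are uniformly noncollapsed and satisfy a uniform Sobolev inequality, and
\begin{equation}\label{eq:gauss}
C_1^{-1}d_{g_j}(p,\cdot)^2-C_1\le f_j\le C_1d_{g_j}(p,\cdot)^2+C_1 ;
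\end{equation}
see \cite[Sections~2, 4 and 7]{JS2} and \cite[Lemma~3.2]{Hallgren}. These constants do not depend on the choice of scales.

\subsection{Tangent shrinkers}
A \emph{polarized Fano fibration} \cite{SZ} is a klt variety, projective with connected fibres over a normal affine variety, with relatively ample anticanonical divisor. It carries a torus action and a field $\xi$ from the torus whose weights on nonconstant homogeneous functions are positive.

Every tangent shrinker has the following properties, by \cite[Theorem~1.3]{JS2} and \cite[Theorems~A, B, C and Sections~2, 5]{HZ}.

\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item The space $Z$ is a simply connected klt variety. It is the metric completion of its smooth locus $Z^\circ$, and the metric and analytic topologies agree. The singular set has Minkowski codimension at least four, and hence zero capacity.
\item The function $f$ is continuous and proper, and on $Z^\circ$
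\[
\Ric(\omega_Z)+\ddbar f=\omega_Z,\qquad R+|\nabla f|^2=f+n,\qquad 0\le R\le\Lambda .
\]
The measure $\nu=\bW_y^{-1}(4\pi)^{-n}e^{-f}dV$ has mass one. We write $\nu=e^{-\phi}$. Then $\phi$ is a locally bounded metric on $-K_Z$ with curvature $\omega_Z$.
\item The field $\im\xi$ generates a compact torus $\bT$ of automorphisms preserving $\nu$, and $(Z,\xi)$ is a polarized Fano fibration. We write $\sigma_a$ for the flow of $\nabla f=\re\xi$, which is complete on $Z^\circ$.
\end{enumerate}

``Invariant'' will mean $\bT$-invariant. Put $\hat f=f+n+1\ge1$. Since $\nabla f(\hat f)=\hat f-1-R$,
\begin{equation}\label{eq:growth}
e^a(\hat f-\Lambda-1)\le\hat f\circ\sigma_a\le e^a\hat f\qquad(a\ge0).
\end{equation}
Together with $\Delta f\le n$, this gives $\operatorname{Vol}\{\hat f<r\}\le Cr^n$. Regional fundamental groups of klt singularities are finite \cite{Braun}, so (Z1) and the Leray sequence of $Z^\circ\subset Z$ give
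\begin{equation}\label{eq:H1}
H^1(Z^\circ,\mathbb R)=0 .
\end{equation}

Along a subsequence, we write $X_j\to Z$ if $Z$ is a tangent shrinker and there are embeddings $\iota_j$ of an exhaustion of $Z^\circ$ into $X$ such that, for every $l\in\mathbb Z$,
\begin{equation}\label{eq:conv}
\iota_j^*(J,g_{j+l},f_{j+l})\longrightarrow\sigma_{-l\log\kappa}^*(J_Z,g_Z,f)\quad\text{in }C^\infty_{\rm loc}(Z^\circ).
\end{equation}
Every subsequence has a further subsequence of this kind, compatible with pointed Gromov-Hausdorff convergence. This follows from smooth convergence on the regular spacetime \cite{BamC,BamS,JS2} and the completeness of $\sigma_a$. Since $\nu$ has mass one, the measures $\nu_{j+l}$ lose no mass in the limit. We usually suppress $\iota_j$.

\subsection{Two \texorpdfstring{$L^2$}{L2} estimates}
Let $\mathcal M$ be $D$ or $Z^\circ$. It admits a complete K\"ahler metric, and it is Stein outside a proper analytic subset. Let $\varphi$ be a smooth metric on $-K_{\mathcal M}$ with positive curvature. By the H\"ormander estimate \cite[Theorem~VIII.6.1]{Dem}, every $\dbar$-closed $(-mK)$-valued $(0,1)$-form $\beta$ in $L^2$ equals $\dbar u$, with
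\begin{equation}\label{eq:horm}
\int|u|^2e^{-(m+1)\varphi}\le\frac1{m+1}\int|\beta|^2_{\ddbar\varphi}\,e^{-(m+1)\varphi}.
\end{equation}

For a holomorphic function $G$ on $\mathcal M$, let $\ell(G)$ be its value on $F$ if $\mathcal M=D$, and its $\bT$-average if $\mathcal M=Z^\circ$. In both cases $\ell(G)$ is a constant. For a plurisubharmonic (psh) metric $\varphi$ on $-K_{\mathcal M}$, set
\[
L(\varphi)=-\log\inf\Bigl\{\int_{\mathcal M}|G|^2e^{-\varphi}:\ \ell(G)=1\Bigr\}.
\]
On $Z^\circ$ we only use invariant metrics, for which $L(\varphi)=-\log\int e^{-\varphi}$. A family $\varphi_t$ is a \emph{subgeodesic} if $\varphi_{\zeta+\bar\zeta}(x)$ is psh in $(x,\zeta)$. Recall from \cite{JM} that $A(v)$ is the supremum of $v(K_{X'/X}+\Sigma)$ over log resolutions $X'$ with reduced simple normal crossing boundary $\Sigma$, and likewise on $Z$.

\begin{lemma}\label{lem:convex}
\begin{enumerate}
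\item If $\varphi_t$ is a subgeodesic and $L(\varphi_t)$ is finite and upper semicontinuous in $t$, then $L(\varphi_t)$ is convex.
\item Let $v$ be a valuation over $y$, respectively a valuation centered on $Z$. Let $\varphi$ be psh and locally bounded on $D$, respectively on $Z$, with $L(\varphi)$ finite. Take finitely many sections $s_k$ of $-m_kK$ and numbers $0\le x_k\le v(s_k)/m_k$, and put
\[
\varphi_t=\max\Bigl\{\varphi,\ \max_k\bigl(m_k^{-1}\log|s_k|^2+tx_k\bigr)\Bigr\}.
\]
Then $L(\varphi_t)\le L(\varphi_0)+A(v)t$ for $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Berndtsson's theorem, and we recall the proof of Guan and Zhou \cite{GZ}. By their optimal extension theorem, a competitor $G$ at $\zeta_0$ extends over a disc centered at $\zeta_0$, so that the mean of $\int|G(\cdot,\zeta)|^2e^{-\varphi}$ is at most its central value. The function $\log|\ell(G(\cdot,\zeta))|^2$ is subharmonic and vanishes at $\zeta_0$. Jensen's inequality then gives the sub-mean value property for $L$.

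For (ii), take a log resolution of $\prod s_k$ and a closed point $q$ in the center of $v$. Choose coordinates at $q$ adapted to $\Sigma$, in which the relative canonical divisor is $\sum b_i\{z_i=0\}$. Put $a_i=v(z_i)$ if $\{z_i=0\}\subset\Sigma$, and $a_i=0$ otherwise. On the polydisc $\{|z_i|^2\le\varepsilon e^{-a_it}\}$, the weight $\varphi_t$ is bounded above uniformly in $t\ge0$. Hence
\[
\int|G|^2e^{-\varphi_t}\ge c\,|G(q)|^2e^{-t\sum a_i(1+b_i)}\ge c\,e^{-A(v)t}
\]
for every competitor, where on $Z^\circ$ we take $G=1$. The function $L(\varphi_t)$ is Lipschitz, convex and at most $C+A(v)t$. Its slopes are therefore at most $A(v)$.
\end{proof}

\section{Bergman measures of a tangent shrinker}\label{sec:bergman}

In this section, we recover the measure $\nu$ and the field $\xi$ of a tangent shrinker from its anticanonical ring. The compact analogue is in \cite{BWN}.

Let $\cR_{m,\lambda}(Z)$ be the space of holomorphic sections $s$ of $-mK$ on $Z^\circ$ with $\mathcal L_\xi s=\lambda s$. We call them \emph{homogeneous of weight $\lambda$}. By normality and (Z3), they are algebraic, each $\cR_{m,\lambda}(Z)$ is finite-dimensional, and their direct sum $\cR(Z)$ is a finitely generated algebra with $Z=\Proj\cR(Z)$. The function $|s|_\phi^2=|s|^2e^{-m\phi}$ is locally bounded on $Z$, and
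\begin{equation}\label{eq:weight}
\nabla f\bigl(\log|s|^2_\phi\bigr)=\lambda-mf .
\end{equation}
Since $f\ge-n$ and backward orbits are bounded, we have $\lambda\ge-nm$. Thus $\deg s=\lambda+(n+1)m$ is at least $m$, and is positive unless $s$ is a constant function.

The cone $C(Z)=\Spec\cR(Z)$ is normal. It is a proper birational contraction of the total space $\Spec_Z\bigoplus_{m\ge0}\mathcal O(-mK_Z)$. The latter is klt, and its canonical sheaf is generated by the tautological volume form $\Omega$, of bidegree $(m,\lambda)=(1,0)$. Hence $C(Z)$ is Gorenstein with canonical singularities, and $\Omega$ generates its canonical sheaf.

The group of bigraded automorphisms of $\cR(Z)$ is $\mathbb C^*\times H$, where $H=\Aut(Z,\xi)$. So $H$ is linear algebraic, and the stabilizer $K\subset H$ of $\nu$ is compact. Call an invariant holomorphic field $\eta$ on $Z^\circ$ \emph{Hamiltonian} if
\[
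\mu_\eta=-\dv_\nu\eta
\]
is real. Such a field acts on each $\cR_{m,\lambda}(Z)$, so it is complete, and $\im\eta$ is tangent to $K$. If $\gamma^\eta_t$ is the flow of $\re\eta$, then
\begin{equation}\label{eq:ham}
\eta=\nabla^{1,0}\mu_\eta,\qquad \partial_t(\gamma_t^{\eta})^*\phi=\mu_\eta\circ\gamma^\eta_t .
\end{equation}
In particular, $(\gamma^\eta_t)^*\phi$ is convex in $t$. We have $\mu_\xi=f$, and the complexification $K^{\mathbb C}\subset H$ consists of the products $k\gamma_1^\eta$ with $k\in K$.

For $m\ge1$, put $N(s)=\int|s|_\phi^2d\nu$ and $M(s)=\sup|s|_\phi^2$. For homogeneous $s$, \eqref{eq:weight} and \eqref{eq:growth} show that $M(s)$ is the supremum over the compact set $\{f\le\lambda/m+n+\Lambda+1\}$. By Fourier expansion under $\bT$, the $L^2$ holomorphic sections have an $N$-orthonormal basis $(s_k)$ of homogeneous sections. Denote their weights by $\lambda_k$, and set
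\[
\rho_m\,dV=\sum_k|s_k|^2_\phi\,\nu,\qquad
\pi_k=\frac{e^{-\lambda_k/m}}{\sum_ie^{-\lambda_i/m}},\qquad
\nu^{(m)}=\sum_k\pi_k|s_k|_\phi^2\,\nu .
\]

\begin{lemma}\label{lem:bergman}
We have $\rho_m\le Cm^n$, and $m^{-n}\rho_m\to(4\pi)^{-n}$ locally uniformly on $Z^\circ$. Moreover, $N\le M\le Cm^ne^{\lambda/m}N$ on $\cR_{m,\lambda}(Z)$.
\end{lemma}

\begin{proof}
For holomorphic $s$, the function $u=|s|^2_\phi e^{-f}$ is locally bounded on $Z$ and satisfies $\Delta u\ge-(m+1)nu$ on $Z^\circ$. The Sobolev inequality passes from $g_j$ to $C_c^\infty(Z^\circ)$, and the singular set has zero capacity. Moser iteration therefore gives $\sup u\le Cm^n\int u\,dV$. This bounds $\rho_m$. It also bounds $M$, by the preceding description of the supremum.

The local limit is the usual one \cite{Tian}. The upper bound follows from the mean value inequality in normal coordinates. The lower bound follows by correcting a cut-off Gaussian section with \eqref{eq:horm}.
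\end{proof}

The \emph{spectrum} of $Z$ is the function $(m,\lambda)\mapsto\dim\cR_{m,\lambda}(Z)$.

\begin{proposition}\label{prop:bergman}
\begin{enumerate}
\item As $m\to\infty$, we have $m^{-n}\sum_ke^{-\lambda_k/m}\to\bW_y$, and $\sum_k\pi_ke^{\lambda_k/2m}$ stays bounded.
\item We have $\int\hat f\,|\nu^{(m)}-\nu|\to0$.
\item If $\eta$ is Hamiltonian and $\mathcal L_\eta s_k=\eta_ks_k$, then $m^{-1}\sum_k\pi_k\eta_k\to0$.
\item The spectra of tangent shrinkers form a countable set.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the Hamiltonian fields $\eta$ from a torus in $K$ which contains $\bT$, and choose the $s_k$ to be eigenvectors of this torus. Pulling back $\rho_mdV$ by $\gamma=\gamma^\eta_{-1/m}$ gives
\begin{equation}\label{eq:shift}
\frac1{m^n}\sum_ke^{-\eta_k/m}|s_k|_\phi^2\,\nu
=e^{(m+1)(\gamma^*\phi-\phi)}\,\gamma^*\Bigl(\frac{\rho_m}{m^n}\,dV\Bigr).
\end{equation}
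The right side converges pointwise to $(4\pi)^{-n}e^{-\mu_\eta}dV$. For $\eta=\xi/2$ it is at most $Ce^{-\hat f/4}dV$, by \eqref{eq:ham}, \eqref{eq:growth} and the boundedness of $\Delta f$.

By finite generation, $\eta_k\ge\lambda_k-\frac12\deg s_k$ for all $\eta$ near $\xi$. So $e^{-\eta_k/m}\le Ce^{-\lambda_k/2m}$, and the same integrable bound holds for these $\eta$. Dominated convergence proves (i) and (ii). It also gives, for $\eta$ near $\xi$,
\begin{equation}\label{eq:Weta}
\frac1{m^n}\sum_ke^{-\eta_k/m}\longrightarrow(4\pi)^{-n}\int e^{-\mu_\eta}dV .
\end{equation}
The limit is finite near $\xi$, so it is smooth and strictly convex there. Its derivative at $\xi$ is a multiple of $\int\mu_\eta d\nu$. This vanishes, because $(\gamma^\eta_t)^*\nu$ has constant mass. Derivatives of convergent convex functions converge, which proves (iii).

For (iv), choose a basis of the characters of $\bT$. The multigraded Hilbert function of $\cR(Z)$ is that of a monomial quotient of a graded polynomial ring, so it lies in a countable set. It determines the upper limit of the left side of \eqref{eq:Weta} for every $\eta$ from $\bT$. This is a convex function whose only minimum is $\xi$. Hence the Hilbert function determines $\xi$, and with it the spectrum.
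\end{proof}

\begin{corollary}\label{cor:jensen}
If $|u|\le C'\hat f$ for some $C'$, and $u\ge m^{-1}\log\bigl(|s_k|^2_\phi/M(s_k)\bigr)+c_k$ for all $k$, then
\[
\int u\,d\nu^{(m)}\ge\sum_k\pi_kc_k-C\,\frac{\log(m+1)}m ,
\]
where $C$ depends only on $Z$.
\end{corollary}

\begin{proof}
Integrate the $k$th inequality against $|s_k|_\phi^2\nu$. Jensen's inequality gives $\int|s_k|^2_\phi\log|s_k|_\phi^2\,d\nu\ge0$. Sum with the weights $\pi_k$, using Lemma~\ref{lem:bergman} and Proposition~\ref{prop:bergman}(i).
\end{proof}

\section{Uniqueness and stability of singular shrinkers}\label{sec:stability}

The aim of this section is Theorem~\ref{thm:shrinker}. All three of its assertions follow from one sharp inequality and its equality case.

\subsection{}
We first identify the initial velocity of a subgeodesic along which $L$ is constant.

\begin{lemma}\label{lem:rigid}
Let $\phi+u_t$, $0<t<1$, be an invariant subgeodesic with $|u_t|\le Ct\hat f$ and $L(\phi+u_t)=0$. Then $u=\lim_{t\to0}u_t/t$ equals $\mu_\eta$ almost everywhere, for a Hamiltonian field $\eta$.
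\end{lemma}

\begin{proof}
By convexity in $t$, the limit exists, $r_t=u_t-tu\ge0$, and $\dot u_t\to u$ in $L^1_{\rm loc}$. Expand $\int e^{-u_t}d\nu=1$ to second order. Dominated convergence gives
\begin{equation}\label{eq:second}
\int u\,d\nu=0,\qquad \int r_t\,d\nu=\frac{t^2}2\int u^2d\nu+o(t^2).
\end{equation}
Let $V$ be a smooth $(1,0)$-field with compact support in $Z^\circ$. Let $0\le\chi\le1$ be a cutoff equal to one on that support. The Levi form of the subgeodesic is nonnegative on $\partial_\zeta-V$, so
\[
\ddot u_t\ge2\re V(\dot u_t)-|V|^2-(u_t)_{i\bar j}V^i\overline{V^j}
\]
as distributions. Pair this with $\chi\nu$, move the spatial derivatives onto the test functions, and integrate twice in $t$. Comparing with \eqref{eq:second} as $t\to0$, we obtain
\[
\int u^2d\nu\ge-2\re\int u\,\dv_\nu V\,d\nu-\int|V|^2d\nu .
\]
Since $V$ is arbitrary, $\dbar u\in L^2$ and $\int|\dbar u|^2d\nu\le\int u^2d\nu$.

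Now let $\chi\in C_c^\infty(Z^\circ)$ be real, invariant and small in $C^2$. Apply \eqref{eq:horm} with $m=0$ and weight $\phi+\chi$, and average over $\bT$. Invariant holomorphic functions are constant, so
\[
\mathcal Q(u',\chi):=\int|\dbar u'|^2_{\omega_Z+\ddbar\chi}\,e^{-\chi}d\nu-\min_c\int(u'-c)^2e^{-\chi}d\nu\ge0
\]
for all real invariant $u'\in W^{1,2}(\nu)$. Thus $\mathcal Q$ attains its minimum at $(u,0)$.

Put $\eta=\nabla^{1,0}u$. By invariance, $\dv_\nu\eta=\Delta u-\bar\xi(u)$ is real. The first variation in $u'$ gives $\dv_\nu\eta=-u$, so $u$ is smooth on $Z^\circ$. Differentiating this equation in holomorphic coordinates, and using $\eta^i\phi_{i\bar j}=u_{\bar j}$, gives $\partial_i(e^{-\phi}\partial_{\bar j}\eta^i)=0$. Therefore
\[
\partial_i\partial_{\bar j}\bigl(\eta^i\overline{\eta^j}e^{-\phi}\bigr)
=\partial_i\Bigl(\bigl(\overline{\eta^j}\partial_{\bar j}\eta^i-u\eta^i\bigr)e^{-\phi}\Bigr)
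=\bigl(|\dbar\eta|^2-|\eta|^2+u^2\bigr)e^{-\phi}.
\]
The first variation in $\chi$ now reads
\[
0=\int\bigl(-\chi_{i\bar j}\eta^i\overline{\eta^j}-\chi|\eta|^2+\chi u^2\bigr)d\nu=-\int\chi\,|\dbar\eta|^2d\nu .
\]
Hence $\eta$ is holomorphic, and $u=\mu_\eta$.
\end{proof}

Call an invariant psh metric $\varphi$ \emph{admissible} if, for some $B,C\ge0$,
\[
\sigma_{-B}^*\phi-C\le\varphi\le\phi+C\hat f .
\]

\begin{lemma}\label{lem:compare}
Let $(\phi',f')$ be a second tangent shrinker structure on $(Z,\xi)$. Then $\phi'$ is admissible, and it defines the same class of admissible metrics.
\end{lemma}

\begin{proof}
Choose a sublevel set $P$ of $f$ such that $\hat f,\hat f'\ge2\Lambda+2$ outside its interior, where $\Lambda$ serves for both structures. Every point outside $P$ is $\sigma_a(x)$ with $x\in\partial P$ and $a\ge0$. By \eqref{eq:growth}, both $\hat f$ and $\hat f'$ are comparable to $e^a$ at this point. The derivative of $\phi'-\phi$ along $\sigma_a$ is $f'-f$, so $|\phi'-\phi|\le C\hat f$. The derivative of $\phi'-\sigma^*_{-B}\phi$ is at least $\hat f'-e^{-B}\hat f-\Lambda-1$, which is nonnegative outside $P$ for large $B$. So $\phi'-\sigma_{-B}^*\phi$ is bounded below. The roles of $\phi$ and $\phi'$ can be exchanged.
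\end{proof}

In place of a weighted Monge-Amp\`ere energy, we use its quantization. For admissible $\varphi$, consider Hermitian forms $N'$ on the spaces $\cR_{m,\lambda}(Z)$ with $\sup|s|^2e^{-m\varphi}\le N'(s)$. Choose the $N$-orthonormal basis $(s_k)$ to be $N'$-orthogonal, and define
\[
\cE(\varphi)=\limsup_{m\to\infty}\ \sup_{N'}\Bigl(-\frac1m\sum_k\pi_k\log N'(s_k)\Bigr).
\]
The sum depends only on the determinants of $N'$ relative to $N$ on the weight spaces. Clearly $\cE(\varphi+c)=\cE(\varphi)+c$. Replacing the reference metric $\phi$ by $(\gamma_1^\eta)^*\phi$ changes the expression in parentheses by $-m^{-1}\sum\pi_k\eta_k$. By Proposition~\ref{prop:bergman}(iii), it does not change $\cE$.

\begin{proposition}\label{prop:onofri}
Every admissible $\varphi$ satisfies $\cE(\varphi)\le L(\varphi)$. If equality holds, then $\varphi=(\gamma_1^\eta)^*\phi+L(\varphi)$ for a Hamiltonian field $\eta$.
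\end{proposition}

\begin{proof}
Normalize $L(\varphi)=0$. We first choose the reference metric in its $K^{\mathbb C}$-orbit. With $h_\eta=(\gamma^\eta_1)^*\phi-\varphi$, let
\[
I(\eta)=\int h_\eta\,e^{-\varphi}=\int\bigl(h_\eta+e^{-h_\eta}-1\bigr)e^{-\varphi}\ge0 .
\]
This is finite by Lemma~\ref{lem:compare}, convex along rays, and lower semicontinuous by Fatou's lemma. If $\eta\ne0$, then $h_{t\eta}\to\infty$ as $t\to\infty$ on the nonempty open set $\{\mu_\eta>0\}$, so $I(t\eta)\to\infty$. The set $\{I\le I(0)\}$ is thus closed and star-shaped and contains no ray. It is therefore compact, and $I$ has a minimum.

Replace $\phi$ by the minimizing metric. It then minimizes $\int(\,\cdot\,-\varphi)e^{-\varphi}$ on its orbit. Differentiating along the convex paths \eqref{eq:ham} gives
\begin{equation}\label{eq:balance}
\int\mu_\eta\,e^{-\varphi}=0\quad\text{for every Hamiltonian }\eta .
\end{equation}

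Let $\phi+u_t$ be the regularized supremum of all invariant subgeodesics below $(1-t)\phi+t\varphi$, for $0<t<1$. One competitor is $\sigma^*_{-Bt}\phi-Ct$. Hence $|u_t|\le Ct\hat f$, and $L(\phi+u_t)$ is finite. By Fatou's lemma, it is upper semicontinuous and its upper limit at $t=1$ is at most $0$. Lemma~\ref{lem:convex}(i) then gives, with $u=\lim_{t\to0}u_t/t$,
\begin{equation}\label{eq:sandwich}
t\int u\,d\nu\le L(\phi+u_t)\le0 .
\end{equation}
For $N'$ as above, further competitors are
\[
\frac1m\Bigl(\log|s_k|^2-(1-t)\log M(s_k)-t\log N'(s_k)\Bigr).
\]
Corollary~\ref{cor:jensen} and Proposition~\ref{prop:bergman}(ii) give $\int u_t\,d\nu\ge t\,\cE(\varphi)$. Letting $t\to0$, we find $\cE(\varphi)\le\int u\,d\nu\le0$.

If $\cE(\varphi)=0$, then $L(\phi+u_t)=0$ by \eqref{eq:sandwich}, and Lemma~\ref{lem:rigid} gives $u=\mu_\eta$. Since $u\le\varphi-\phi$, \eqref{eq:balance} yields $0\le-I(0)$. Thus $\varphi=\phi$.
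\end{proof}

\begin{corollary}\label{cor:BM}
Every tangent shrinker structure $\phi'$ on $(Z,\xi)$ is of the form $(\gamma_1^\eta)^*\phi$. Moreover, $H=K^{\mathbb C}$, so $H$ is reductive.
\end{corollary}

\begin{proof}
Let $N'$ and $\cE'$ be the $L^2$ form and the energy defined by $\phi'$. By Lemma~\ref{lem:bergman}, the forms $Cm^ne^{\lambda/m}N'$ compete in $\cE(\phi')$, and the forms $Cm^ne^{\lambda/m}N$ compete in $\cE'(\phi)$. The scalar factors contribute $o(1)$ and the determinants cancel, so $\cE(\phi')+\cE'(\phi)\ge0$. Both terms are nonpositive by Proposition~\ref{prop:onofri}, so its equality case applies. For the second assertion, take $\phi'=h^*\phi$ with $h\in H$.
\end{proof}

\subsection{}
We turn to stability. The next lemma will also be applied to valuations over $y$.

\begin{lemma}\label{lem:ray}
For each $B>0$ there are numbers $\varepsilon_m(B)\to0$ with the following property. Let $(s_k)$ be any orthonormal homogeneous basis in degree $m$, and let $0\le x_k\le B\deg(s_k)/m$, with finitely many $x_k$ nonzero. Put
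\begin{equation}\label{eq:ray}
u_t=\max\Bigl\{0,\ \max_{x_k\ne0}\Bigl(\frac1m\log\frac{|s_k|_\phi^2}{M(s_k)}+tx_k\Bigr)\Bigr\}.
\end{equation}
If $L(\phi+u_t)\le at$ for $0\le t\le1$, then $\sum\pi_kx_k\le a+\varepsilon_m(B)$.
\end{lemma}

\begin{proof}
Pull back the inequality $m^{-1}\log(|s_k|^2/M(s_k))\le\phi$ by $\sigma_{Bt}$. This gives
\begin{equation}\label{eq:raybound}
0\le u_t\le\sigma_{Bt}^*\phi-\phi+(n+1)Bt\le(e^{Bt}-1)\hat f .
\end{equation}
Hence $at\ge1-\int e^{-u_t}d\nu\ge\int u_t\,d\nu-C_Bt^2$. By Corollary~\ref{cor:jensen},
\[
\sum\pi_kx_k\le a+C_Bt+C_B\int\hat f\,|\nu^{(m)}-\nu|+C\,\frac{\log(m+1)}{mt}.
\]
Take $t=m^{-1/2}$.
\end{proof}

We shall twice use the following fact. Two filtrations of a finite-dimensional space, with order functions $a$ and $b$, have a common compatible basis.
\begin{itemize}
\item[$(*)$] If $a\le\alpha$ and $b-a\ge\beta$ on the nonzero elements of a subspace $E$, then at least $\dim E$ basis vectors satisfy both inequalities.
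\end{itemize}
Indeed, suppose that a nonzero $s\in E$ lies in the span of the other basis vectors. A basis vector $e$ occurring in $s$ with $a(e)=a(s)$ gives $b(s)\le b(e)<a(s)+\beta$, a contradiction.

For a valuation $v$ on $Z$, let $S_m(v)$ be the supremum of $m^{-1}\sum\pi_kv(s_k)$ over homogeneous bases. It is attained by bases compatible with $v$ on each weight space, and these can be taken orthonormal.

An equivariant special test configuration is the Rees construction of an invariant valuation $v$. The weights of its $\mathbb C^*$-action on the sections of $-mK$ over the central fibre are $v(s_k)-mA(v)$. Its Futaki invariant, the derivative of the weighted volume in this direction, is therefore a positive multiple of $A(v)-\lim S_m(v)$. K-semistability means that this is always nonnegative. K-polystability means that, in addition, it vanishes only for products \cite{SZ}.

\begin{proposition}\label{prop:Kstable}
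\begin{enumerate}
\item There are numbers $\varepsilon_m\to0$ such that $S_m(v)\le(1+\varepsilon_m)A(v)$ for all valuations $v$ on $Z$.
\item If $\limsup S_m(v)=A(v)<\infty$, then there is a Hamiltonian field $\eta$ such that $v(s)-mA(v)$ is the least $\eta$-weight occurring in $s$, for all homogeneous $s$.
\end{enumerate}
In particular, $(Z,\xi)$ is K-polystable.
\end{proposition}

\begin{proof}
By Li's Izumi inequality \cite[Theorem~3.1]{Li}, a function $s$ on $C(Z)$ has log canonical threshold at least $c/\ord_o(s)$ at the vertex $o$. For homogeneous $s$ we have $\ord_o(s)\le C\deg s$, and the threshold at $o$ bounds the threshold on all of $C(Z)$ from below. Locally over $Z$, the complement of $\Spec\bigoplus_\lambda\cR_{0,\lambda}(Z)$ in $C(Z)$ is a quasi-\'etale quotient of the product of $\mathbb C^*$ with an index one cover. The same bound therefore holds on $Z$, that is,
\[
v(s)\le BA(v)\deg s
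\]
with $B$ independent of $v$ and $s$. Normalize $A(v)=1$, and apply Lemmas~\ref{lem:convex}(ii) and \ref{lem:ray} with $x_k=v(s_k)/m$ for an arbitrary finite set of indices. This proves (i).

For (ii), choose a compatible orthonormal basis in every degree $m\ge1$. Define $u_t$ as in \eqref{eq:ray}, with $x_k=v(s_k)/m$, but take the regularized supremum over all $m$ and $k$. By \eqref{eq:raybound}, the metrics $\varphi_t=\phi+u_t-A(v)t$ are admissible and locally Lipschitz in $t\ge0$. Lemma~\ref{lem:convex}(ii) and monotone convergence give $L(\varphi_t)\le0$.

By the Cauchy-Schwarz inequality, the diagonal forms
\[
N'(s_k)=\dim\cR_{m,\lambda_k}(Z)\,M(s_k)\,e^{-tv(s_k)}
\]
compete in $\cE(\phi+u_t)$. The dimension factor is bounded by a power of $\deg s_k+1$, so $\cE(\varphi_t)\ge0$. Proposition~\ref{prop:onofri} shows that $L(\varphi_t)=0$ for all $t$, and that for each $t_1>0$ we have $\varphi_{t_1}=(\gamma^\eta_{t_1})^*\phi$ with $\eta$ Hamiltonian.

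Restrict $\varphi_t-(\gamma_t^\eta)^*\phi$ to a holomorphic strip $\zeta\mapsto(\exp(-\zeta\eta)x,\zeta)$, where $0\le t=\zeta+\bar\zeta\le t_1$. It is bounded and subharmonic, and it vanishes on the boundary. So it is nonpositive. Both metrics have $L=0$, so they coincide. In particular, $\eta$ does not depend on $t_1$.

Let $w(s)$ be the least $\eta$-weight of $s$, plus $mA(v)$. The definition of $u_t$ now gives
\[
N\bigl((\gamma^\eta_{-t})^*s_k\bigr)\le M(s_k)\,e^{-t(v(s_k)-mA(v))}\qquad(t\ge0),
\]
and hence $w\ge v$. Suppose that $w(s)-v(s)=\delta>0$ for some $s\in\cR_{m_0,\lambda_0}(Z)$. With $l=\lfloor m/(2m_0+2)\rfloor$, we have $w-v\ge l\delta$ on every space $s^l\cR_{m-lm_0,\lambda}(Z)$. By $(*)$ and Proposition~\ref{prop:bergman}(i), in a basis compatible with $v$ and $w$, the vectors with $w-v\ge l\delta$ have total $\pi$-weight bounded below. The $\pi$-average of $w/m$ tends to $A(v)$ by Proposition~\ref{prop:bergman}(iii). Thus $\limsup S_m(v)<A(v)$, a contradiction.

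Finally, the filtration in (ii) is split by the grading of $\eta$, so its Rees construction is a product.
\end{proof}

Corollary~\ref{cor:BM} and Proposition~\ref{prop:Kstable} prove Theorem~\ref{thm:shrinker}.

\section{Holomorphic sections along the flow}\label{sec:sections}

We now transplant homogeneous sections from a tangent shrinker to $X$. As in \cite[Section~6]{JS2}, \eqref{eq:psi} shows that
\[
e^{-\phi_j}=\bW_y^{-1}(4\pi)^{-n}e^{-w_j}dV_{g_j}
\]
defines a metric $\phi_j$ on $-K_D$ whose curvature is the K\"ahler form $\omega_j$ of $g_j$. The functions $w_j$ need not be bounded on unit balls, and the main task is to remove their pluriharmonic part.

\begin{lemma}\label{lem:local}
Fix $m,k\ge0$. For a local holomorphic section $s$ of $-mK_D$, use the norm $|s|^2=|s|_{g_j}^2e^{-kw_j}$ and its Chern connection. The following hold with $C$ independent of $j$.
\begin{enumerate}
\item If $s$ is defined on $B_{g_j}(x,1)$, then $|s|^2(x)\le C\int_{B_{g_j}(x,1)}|s|^2dV_{g_j}$.
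\item If $|s|\le1$ on $B_{j-1}(r+3C_0+2)$, then $|\nabla s|\le C$ on $B_j(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale the flow on $[1-\tau_{j-1},1-\tau_j]$ by $\tau_j^{-1}$. Extend the norm to this interval using the evolving metric and the weight $k\psi/\tau_j$. The scalar curvature and $\partial_t\log|s|^2$ are then bounded. By \eqref{eq:psi}, $\square\log|s|^2=0$ away from the zeros of $s$. In particular, $\Delta|s|^2\ge-C|s|^2$, and Moser iteration gives (i).

The bundle curvature $\Theta$ satisfies $|\Theta|\le C(1+|\Ric|)$. Put $h=\log|s|^2$ and $q=|\nabla s|$. From $\square|\partial h|^2=-|h_{ij}|^2-|h_{i\bar j}|^2$ we obtain
\[
\square|s|^2=-q^2,\qquad
\square q^2\le-|s|^2\bigl(|h_{ij}+h_ih_j|^2+|\Theta|^2\bigr)+2|\Theta|q^2 .
\]
Since $2|\partial q|^2\le|s|^2(|h_{ij}+h_ih_j|^2+|\Theta|^2)$, it follows that $\square q\le|\Theta|q$ where $q>0$.

Let $b=R+\Lambda+1$, so that $1\le b\le C$ and $\square b=|\Ric|^2$. The function $P=q^{3/2}b^{-1/2}$ is convex in $(q,b)$. Hence
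\[
\square P\le\Bigl(\frac32|\Theta|-\frac{|\Ric|^2}{2b}\Bigr)P\le CP .
\]
Thus $Q=P^{4/3}$ is comparable to $q^2$ and satisfies $\square Q\le CQ-|\nabla Q|^2/(4Q)$.

Let $\varrho$ solve the heat equation with initial value $d_{g_{j-1}}(p,\cdot)$. It has bounded gradient, and by \eqref{eq:moment} it stays within $C_0$ of its initial value. Let $\chi$ be a cutoff of $\varrho$ between the levels $r+2C_0$ and $r+2C_0+1$, multiplied by a cutoff in time which vanishes initially. Then $|\nabla\chi|+|\square\chi|\le C$, so $\square(\chi^2Q+C'|s|^2)\le0$ where $Q>0$, for large $C'$. The maximum principle on the support of $\chi$, together with \eqref{eq:nested}, proves (ii).
\end{proof}

Suppose that $X_j\to Z$. We say that holomorphic sections $s_j$ of $-mK_X$ converge \emph{strongly} to $s$ if they converge smoothly on $Z^\circ$ and if, for every $r$, they are defined on $B_j(r)$ for large $j$, with $|s_j|_{g_j}\le C_r$ there.

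\begin{proposition}\label{prop:approx}
Suppose that $X_j\to Z$.
\begin{enumerate}
\item There are functions $G_j\in\mathcal O(D)$ such that $\int_D|G_j|^2e^{-\phi_j}\to1$ and $|G_j|^2e^{-w_j}\to e^{-f}$ locally uniformly on $Z^\circ$. Moreover, for every $r$ and all large $j$,
\[
C_r^{-1}\le|G_j|^2e^{-w_j}\le C_r\quad\text{on }B_j(r).
\]
\item Every $s\in\cR_{m,\lambda}(Z)$, $m\ge0$, is a strong limit of holomorphic sections.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $b_j=(w_j-f_j)/2$. By \eqref{eq:psi} and the soliton equation, the real one-forms $\alpha_j=\sqrt{-1}(\dbar-\partial)b_j$ satisfy $d\alpha_j\to0$ smoothly on $Z^\circ$; compare the one-form method of \cite{JS1}. By \eqref{eq:H1}, every compact domain $P\subset Z^\circ$ lies in a larger one $P'$ such that $H_1(P,\mathbb R)\to H_1(P',\mathbb R)$ vanishes. On $P'$ the exact forms $d\alpha_j$ have primitives tending to zero. These differ from $\alpha_j$ by forms which are exact on $P$. A diagonal argument therefore gives real functions $\beta_j$ with
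\[
\dbar\bigl(b_j+\sqrt{-1}\beta_j\bigr)\to0\quad\text{locally uniformly on }Z^\circ .
\]
Set $e_j=\exp(b_j+\sqrt{-1}\beta_j)$, so that $|e_j|^2e^{-\phi_j}=\nu_j$.

The section $s$ is locally bounded and $N(s)<\infty$. For $m=0$ the latter follows from \eqref{eq:growth}. By (Z1), there are cutoffs $\chi\in C^\infty_c(Z^\circ)$ for which
\[
\int\bigl(|\nabla\chi|^2+(1-\chi)^2\bigr)|s|^2_\phi\,d\nu
\]
is arbitrarily small. Transport $\chi s$ by $\iota_j$, project it to a section of $-mK_X$, and multiply by $e_j^{m+1}$. Correct the result by \eqref{eq:horm} on $D$, with weight $\phi_j$. If the cutoffs vary slowly enough with $j$, we obtain holomorphic sections $\tilde s_j$ on $D$ with
\[
\int_D|\tilde s_j|^2e^{-(m+1)\phi_j}\to N(s),\qquad
\tilde s_j/e_j^{m+1}\to s\quad\text{in }L^2_{\rm loc}(Z^\circ).
\]
By Lemma~\ref{lem:local} with $k=m+1$, the functions $|\tilde s_j|_{g_j}^2e^{-(m+1)w_j}$ are uniformly bounded and uniformly Lipschitz on each $B_j(r)$.

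Let $G_j$ be the function obtained from $s=1$. Only the lower bound in (i) remains to be shown. Let $x\in B_j(r)$ and $0<\varepsilon<1$. By \eqref{eq:gauss} and noncollapsing, $\nu_j(B_{g_j}(x,\varepsilon))\ge c(r,\varepsilon)$. Since no mass is lost, this ball meets $\iota_j(P)$ for large $j$, where $P\subset Z^\circ$ is a compact set depending only on $r$ and $\varepsilon$. At a point of the intersection, \eqref{eq:gauss} gives
\[
|G_j|^2e^{-w_j}\ge e^{-f_j}-o(1)\ge c(r).
\]
Choosing $\varepsilon$ small in terms of $c(r)$ and the Lipschitz bound proves (i). For (ii), take $s_j=\tilde s_j/G_j^{m+1}$.
\end{proof}

\section{The valuation of the flow}\label{sec:valuation}

We next measure the decay of a germ along the flow, following \cite[Section~3]{DS}.

Put $\Omega_j=\{f_j<A_0\}$. By \eqref{eq:gauss}, we can fix $A_0>\Lambda+1$ with $B_j(C_0+2)\subset\Omega_j$, and then $r_0$ with $\Omega_j\subset B_j(r_0)$. Now fix $\kappa$ with $r_0\sqrt\kappa<1$. For large $j$, \eqref{eq:dist} and \eqref{eq:nested} give
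\[
F\subset\Omega_{j+1}\subset B_j(C_0+1).
\]
The sets $\Omega_j$ form a neighborhood basis of $F$. For fixed $m$, let $\mathcal H_j$ be the space of holomorphic sections of $-mK_X$ on $\Omega_j$ with
\[
\|s\|_j^2=\int_{\Omega_j}|s|^2_{g_j}\,d\nu_j<\infty .
\]
Define $\|\cdot\|_Z$ in the same way on $\{f<A_0\}$.

\begin{lemma}\label{lem:limit}
Let $X_j\to Z$ and $\|s_j\|_j\le C$. Then a subsequence converges on $Z^\circ\cap\{f<A_0\}$ to $s=\sum_\lambda s_\lambda$, with $s_\lambda\in\cR_{m,\lambda}(Z)$. Moreover, $\|s\|_Z\le\liminf\|s_j\|_j$, and
\begin{equation}\label{eq:norms}
\|s_j\|_{j+l}^2\longrightarrow\sum_\lambda\kappa^{l\lambda}\|s_\lambda\|_Z^2\qquad(l\ge1).
\end{equation}
If the convergence is strong, then \eqref{eq:norms} holds for all $l\in\mathbb Z$.
\end{lemma}

\begin{proof}
Interior estimates and Fatou's lemma give the limit and the inequality. Its Fourier components under $\bT$ extend to $Z^\circ$ by the flow $\sigma_a$. They are orthogonal on every sublevel set of $f$. By Lemma~\ref{lem:local}(i) and \eqref{eq:basic}, $|s_j|_{g_{j+l}}$ is uniformly bounded on $\Omega_{j+l}$ for each $l\ge1$. Since no mass is lost, \eqref{eq:norms} follows from \eqref{eq:conv} and $\sigma_a^*s_\lambda=e^{a\lambda/2}s_\lambda$.

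For $l\le0$, the set $\Omega_{j+l}$ lies in a ball $B_j(r_l)$, by the distance distortion estimate under bounded scalar curvature \cite[Theorem~1.1]{BZ}. The same argument then applies to a strongly convergent sequence.
\end{proof}

\begin{lemma}\label{lem:countable}
Let $a_j$ be real numbers such that $a_j\to a(Z)\in\mathbb R$ along every subsequence with $X_j\to Z$. If $a(Z)$ takes countably many values, then it takes only one.
\end{lemma}

\begin{proof}
The sequence is bounded. By \eqref{eq:conv}, $X_{j_i}\to Z$ implies $X_{j_i+1}\to Z$, so $a_{j+1}-a_j\to0$. The set of limit values is therefore an interval.
\end{proof}

Define $q_j(s)$ by $\|s\|_{j+1}^2=\kappa^{q_j(s)}\|s\|_j^2$.

\begin{proposition}\label{prop:three}
All tangent shrinkers at $p$ have the same spectrum. Fix $m$ and a number $\gamma$ which is not a weight in degree $m$. Then the following hold for all large $j$.
\begin{enumerate}
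\item There is a subspace of $\mathcal H_j$ of dimension $\sum_{\lambda<\gamma}\dim\cR_{m,\lambda}(Z)$ on whose nonzero elements $q_j<\gamma$.
\item If $0\ne s\in\mathcal H_j$ and $q_j(s)\le\gamma$, then $q_{j+1}(s)<\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a_j$ be the supremum, over $k$-dimensional subspaces of $\mathcal H_j$, of the minimum of $\|s\|^2_{j+1}/\|s\|_j^2$. Suppose that $X_j\to Z$, and let $\lambda_k$ be the $k$th smallest weight of $Z$ in degree $m$, counted with multiplicity. We set $a_j=0$ or $\lambda_k=\infty$ if the relevant dimension is less than $k$.

Proposition~\ref{prop:approx}(ii) and Lemma~\ref{lem:limit} give $\liminf a_j\ge\kappa^{\lambda_k}$. Conversely, suppose that the ratio is at least $a>0$ on $k$-dimensional subspaces. Choose bases orthonormal for $\|\cdot\|_{j+1}$. By Lemma~\ref{lem:limit}, their limits span a $k$-dimensional space on which $\sum\kappa^\lambda\|s_\lambda\|_Z^2\ge a\|s\|_Z^2$. So $a\le\kappa^{\lambda_k}$, and $a_j\to\kappa^{\lambda_k}$. Proposition~\ref{prop:bergman}(iv) and Lemma~\ref{lem:countable} show that $\lambda_k$ does not depend on $Z$. This also proves (i).

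If (ii) fails for infinitely many $j$, normalize $\|s_j\|_{j+1}=1$ and pass to a limit. The numbers $c_\lambda=\kappa^\lambda\|s_\lambda\|^2_Z$ satisfy
\[
\sum c_\lambda=1,\qquad\sum c_\lambda\bigl(\kappa^{\gamma-\lambda}+\kappa^{\lambda-\gamma}\bigr)\le2 .
\]
This is impossible, because $\gamma$ is not a weight.
\end{proof}

Let $0\ne s\in\cR_m$. The numbers $q_j(s)$ are bounded below by Lemma~\ref{lem:local}(i). By Proposition~\ref{prop:three}(ii), they have a limit
\[
\sd(s)=\lim_jq_j(s)=\lim_j\frac{\log\|s\|_j^2}{\log\tau_j}.
\]
By \eqref{eq:basic}, $B_j(1)$ contains the $g(0)$-ball of radius $\tau_j^C$ about $p$, and on this ball $|s|_{g(0)}\le C_m\tau_j^{-Cm}\|s\|_j$. Combining this with the diameter bound for $\Phi(\Omega_j)$, we get
\begin{equation}\label{eq:dbounds}
\sd(s)\le C(m+\ord_ps)<\infty,\qquad \sd\ge1\ \text{ on }\mathfrak m .
\end{equation}
Clearly $\sd(s+s')\ge\min\{\sd(s),\sd(s')\}$. For each $m$ and $\lambda$, choose any complement $E_{m,\lambda}$ of $\{\sd>\lambda\}$ in $\{\sd\ge\lambda\}\subset\cR_m$, and identify it with $\gr_\sd^\lambda\cR_m$.

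\begin{proposition}\label{prop:graded}
We have $\sd(ss')=\sd(s)+\sd(s')$. Let $X_j\to Z$. After passing to a subsequence, there are isometries
\[
I_j:\bigl(\cR_{m,\lambda}(Z),\|\cdot\|_Z\bigr)\longrightarrow\bigl(E_{m,\lambda},\|\cdot\|_j\bigr)
\]
onto $E_{m,\lambda}$, defined for large $j$ depending on $(m,\lambda)$, such that:
\begin{enumerate}
\item $I_js\to s$ strongly;
\item $I_j^{-1}(I_js\cdot I_js')\to ss'$, where the product is taken in $\gr_\sd\cR$.
\end{enumerate}
If a set of bidegrees generates $\cR(Z)$, then it generates $\gr_\sd\cR$. In particular, $\gr_\sd\cR$ is finitely generated.
\end{proposition}

\begin{proof}
Let $E\subset\cR_m$ be finite-dimensional, with $a\le\sd\le b$ on $E\setminus0$. Choose $\varepsilon>0$ such that $a-\varepsilon$ and $b+\varepsilon$ are not weights. We claim that, for large $j$,
\[
a-\varepsilon<q_j<b+\varepsilon\quad\text{on }E\setminus0 .
\]
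The first inequality follows from Proposition~\ref{prop:three}(ii). For the second, the sets $\{q_j<b+\varepsilon\}$ form an increasing open cover of the compact space $\mathbb P(E)$.

So if $s_j\in E$ and $\|s_j\|_j=1$, then $\|s_j\|_{j-l}$ is bounded for each $l$. By \eqref{eq:nested} and Lemma~\ref{lem:local}(i), a subsequence converges strongly. Letting $l\to\pm\infty$ in \eqref{eq:norms}, we see that the limit has norm one and that its weights lie in $[a,b]$.

Applied to $\mathbb Cs$ and $\mathbb Cs'$, this shows that multiples of $ss'$ converge strongly to a nonzero section of weight $\sd(s)+\sd(s')$. This proves additivity. Applied to subspaces of $E_{m,\lambda}$, it gives $\dim E_{m,\lambda}\le\dim\cR_{m,\lambda}(Z)$. By Proposition~\ref{prop:three}(ii), the subspace in Proposition~\ref{prop:three}(i) injects into $\cR_m/\{\sd>\gamma\}$. Hence all these inequalities are equalities. Limits of orthonormal bases now define $I_j$ and give (i).

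For (ii), let $\lambda$ be the weight of $ss'$. In $\cR$ we can write $I_js\cdot I_js'=I_jc_j+r_j$, where $c_j$ has weight $\lambda$ and $r_j$ lies in a fixed finite-dimensional space on which $\sd>\lambda$. By the above, the two summands are asymptotically orthogonal, so they are bounded. Limits of $r_j$ contain only weights greater than $\lambda$. Hence $c_j\to ss'$.

Finally, fix a bidegree. By (ii), for large $j$ it is spanned in $\gr_\sd\cR$ by products of elements of the generating bidegrees. This property does not depend on $j$.
\end{proof}

\section{Uniqueness of the tangent flow}\label{sec:unique}

To prove Theorem~\ref{thm:unique}, we show that $\gr_\sd\cR$ has only countably many degenerations with reductive automorphism group. This rests on a form of Luna's slice argument.

\begin{lemma}\label{lem:orbits}
Let a reductive group $\mathsf G$ act linearly on a projective space $\mathbb P$, and let $O$ be an orbit. Then $\overline O$ contains only finitely many orbits with reductive stabilizer. Each point $z$ of such an orbit is the limit of a point of $O$ under a one-parameter subgroup of $\mathsf G_z$.
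\end{lemma}

\begin{proof}
Since $\mathsf G_z$ is reductive, there is a $\mathsf G_z$-stable affine space $P$ through $z$ which is complementary to the orbit of $z$. The map $\mathsf G\times_{\mathsf G_z}P\to\mathbb P$ is \'etale at $[1,z]$. Polynomials fixed by $\mathsf G_z$ separate $z$ from any closed $\mathsf G_z$-stable set not containing it. Deleting the zero set of such a polynomial, we may assume that the map is \'etale everywhere.

Its fibres are then finite, so $O\cap P$ is a finite union of $\mathsf G_z$-orbits. The map is open, so $\overline O\cap P$ is the union of their closures. Shrinking $P$ again, we may assume that each closure contains $z$. Then $\{z\}$ is the only closed orbit in $\overline O\cap P$, and the Hilbert-Mumford criterion gives the last assertion.

The set $U_z=\mathsf G\cdot(\overline O\cap P)$ is open in $\overline O$, and every orbit in it has $z$ in its closure. So $\mathsf Gz$ is the only orbit of its dimension in $U_z$. For each $d$, the points with reductive stabilizer and $d$-dimensional orbit are covered by finitely many of their neighborhoods $U_z$, since $\overline O$ is Noetherian. Hence they form finitely many orbits.
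\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
For an integer $d$, let $V_d$ be the sum of the graded pieces of $\gr_\sd\cR$ with $0<\deg\le d$. Let $\mathsf G_d$ be the product of their general linear groups. Consider the bigraded ideals of $\Sym V_d$ whose quotient has the Hilbert function of $\gr_\sd\cR$. They form a projective scheme, embedded $\mathsf G_d$-equivariantly in a finite product of Grassmannians \cite{HS}.

Suppose that $X_j\to Z$ and that $\cR(Z)$ is generated in $\deg\le d$. Identify its generating pieces with $V_d$. By Proposition~\ref{prop:graded}, the ideal of $\cR(Z)$ lies in the closure of the $\mathsf G_d$-orbit of the ideal of $\gr_\sd\cR$. Its stabilizer is $\mathbb C^*\times\Aut(Z,\xi)$, which is reductive by Corollary~\ref{cor:BM}. Lemma~\ref{lem:orbits} leaves finitely many possibilities for $(Z,\xi)$ for each $d$. By Corollary~\ref{cor:BM} again, the limits of the $X_j$ fall into countably many isomorphism classes of shrinkers.

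Now fix $d$. Let $\Psi$ be a continuous function of the multiplication tables in $\deg\le d$ which is unchanged by unitary changes of basis in each bidegree. Evaluate it on $(\gr_\sd\cR,\|\cdot\|_j)$ in orthonormal bases. By Proposition~\ref{prop:graded}, these values converge to $\Psi(\cR(Z),\|\cdot\|_Z)$ whenever $X_j\to Z$. By Lemma~\ref{lem:countable}, this number is the same for all limits $Z$.

Such functions separate the orbits of a compact group. Hence, for any two limits $Z$ and $Z'$, the algebras $\cR(Z)$ and $\cR(Z')$ have isomorphic truncations for every $d$. They are finitely presented, so they are isomorphic as bigraded algebras. Thus $(Z,\xi)\cong(Z',\xi')$, and the shrinkers are isomorphic by Corollary~\ref{cor:BM}. Any two tangent shrinkers occur as limits for one choice of $(\tau_j)$, and the conjugate heat flow depends only on $y$. This proves (i).

For (ii), it suffices to show that $\xi$ vanishes at every limit $p_\infty$ of $p$. Choose $m$ so divisible that $\cR_m$ has no base point and $-mK_Z$ is relatively very ample. By \eqref{eq:dbounds}, there is a largest value $\lambda_p$ of $\sd$ on the germs in $\cR_m$ which do not vanish at $p$. Subtracting multiples of a germ which attains it, we can choose every $E_{m,\lambda}$ with $\lambda\ne\lambda_p$ to consist of germs vanishing at $p$.

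By Proposition~\ref{prop:graded}(i) and Lemma~\ref{lem:local}(ii), all sections in $\cR_{m,\lambda}(Z)$ with $\lambda\ne\lambda_p$ then vanish at $p_\infty$. Homogeneous sections of $-mK_Z$ embed $Z$ equivariantly in a projective space, so $p_\infty$ is fixed by $\sigma_a$. The fixed set is compact, since it lies over the vertex of the affine base.
\end{proof}

\section{The optimal degeneration}\label{sec:optimal}

It remains to prove Theorem~\ref{thm:optimal}. Fix a subsequence with $X_j\to Z$.

\subsection{The minimizing valuation}
Extend $\sd$ to quotients of elements of $\cR$, that is, to meromorphic sections. On meromorphic functions it is a valuation $v_*$, which lies over $y$ by \eqref{eq:dbounds}. Let $-a_*$ be the value of $\sd$ on a local generator of $-K_X$ at the center of $v_*$. Then $\sd=v_*-ma_*$ on $\cR_m$, and Propositions~\ref{prop:graded} and \ref{prop:bergman}(i) give
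\[
\bW(v_*)=e^{A(v_*)-a_*}\,\bW_y .
\]

\begin{lemma}\label{lem:discrepancy}
We have $A(v_*)\le a_*$, and hence $\bW(v_*)\le\bW_y$.
\end{lemma}

\begin{proof}
Take a log resolution $(X',\Sigma)$ and a closed point in the center of $v_*$. Choose meromorphic functions $z_1,\dots,z_n$ which are coordinates there, with $\Sigma=\{z_1\cdots z_r=0\}$. Replace $z_i$ by $1+z_i$ for $i>r$. The meromorphic section
\[
\Xi=(d\log z_1\wedge\dots\wedge d\log z_n)^{-1}
\]
of $-K_X$ satisfies $v_*(\Xi)=v_*(K_{X'/X}+\Sigma)$.

Along a further subsequence, constant multiples of each $z_i$ converge to a quotient of nonzero homogeneous sections. So $\Xi^{-1}$, without any rescaling, converges on a dense open subset of $Z^\circ$. Write $\Xi=s/s'$ with $s,s'\in\cR$. Then $s'/\|s\|_j$ converges on that subset, while $s'/\|s'\|_j$ has a nonzero limit. Hence $\|s'\|_j\le C\|s\|_j$ along the subsequence, and $\sd(\Xi)\le0$. This says that $v_*(\Xi)\le a_*$.
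\end{proof}

The next lemma transfers the stability inequality from $Z$ to $X$.

\begin{lemma}\label{lem:transfer}
Let $v$ be a valuation over $y$, and fix $m\ge1$. Let $(e_k)$ be a union of bases of finitely many spaces $E_{m,\lambda}$. Put $\lambda_k=\sd(e_k)$, with the corresponding numbers $\pi_k$. If
\[
0\le x_k\le\min\bigl\{v(e_k)/m,\ B(\lambda_k/m+n+1)\bigr\},
\]
then $\sum\pi_kx_k\le A(v)+\varepsilon_m(B)$.
\end{lemma}

\begin{proof}
Shrink $D$ so that all the $e_k$ are defined on it. In each $E_{m,\lambda}$, apply the Gram-Schmidt process for the form $N\circ I_j^{-1}$, in order of decreasing $x_k$. This gives sections $s_{k,j}$ with $v(s_{k,j})\ge mx_k$. Along a subsequence they converge strongly to $N$-orthonormal homogeneous sections $s_k$. Define $u_t$ by \eqref{eq:ray}. With $G_j$ from Proposition~\ref{prop:approx}, put
\[
\phi_j+u_{j,t}=\max\Bigl\{\phi_j,\ \max_k\Bigl(\frac1m\log\frac{|s_{k,j}G_j^m|^2}{M(s_k)}+tx_k\Bigr)\Bigr\}.
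\]
For fixed $t\ge0$, the functions $u_{j,t}\ge0$ are uniformly bounded on each $B_j(r)$, and they converge to $u_t$ on $Z^\circ$. Let
\[
J_j(t)=\inf\Bigl\{\int_D|G|^2e^{-\phi_j-u_{j,t}}:\ G\in\mathcal O(D),\ G=G_j\text{ on }F\Bigr\}.
\]
Since $G_j\ne0$ on $F$, Lemma~\ref{lem:convex}(ii) gives $J_j(t)\ge e^{-A(v)t}J_j(0)$. Testing with $G_j$ gives $\limsup J_j(t)\le\int e^{-u_t}d\nu$.

We claim that $\liminf J_j(0)\ge1$. Let $G_j'$ be nearly minimizing. By Proposition~\ref{prop:approx}(i) and Lemma~\ref{lem:local}(i), a subsequence of $G_j'/G_j$ converges strongly to a holomorphic function $G$. The germ of $G'_j/G_j-1$ lies in $\mathfrak m$. Choose $\gamma\in(0,1)$ which is not a weight in degree zero. Then \eqref{eq:dbounds} and Proposition~\ref{prop:three}(ii) give
\[
\|G_j'/G_j-1\|_{j+l}^2\le C\kappa^{l\gamma}\qquad(l\ge0).
\]
By \eqref{eq:norms}, the $\bT$-average of $G$ is $1$. Since $u_0=0$, Fatou's lemma gives $\liminf J_j(0)\ge\int|G|^2d\nu\ge1$.

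Therefore $L(\phi+u_t)\le A(v)t$, and Lemma~\ref{lem:ray} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(i)]
Let $A(v)<\infty$. The subspaces $\{\sd\ge a\}$ and $\{v\ge a\}$ of $\cR_m$ contain $\mathfrak m^l\cR_m$ with $l=O(a+m)$. So their codimensions are bounded by a polynomial in $a+m$. Choose a basis $(e_k)$ of $\cR_m$ modulo $\{\sd\ge m^2\}\cap\{v\ge m^2\}$ which is compatible with both filtrations. Set
\[
\lambda_k=\min\{\sd(e_k),m^2\},\qquad v_k=\min\{v(e_k),m^2\},\qquad h_k=\frac{v_k-\lambda_k}m-A(v).
\]
Define $\pi_k$ from $\lambda_k$, with the same denominator as in Section~\ref{sec:bergman}. The truncation produces errors of order $m^Ce^{-m}$. Hence
\[
\sum\pi_k\to1,\qquad \frac1m\sum\pi_k\lambda_k\to0,\qquad
\frac{\bW(v)}{\bW_y}=\limsup_m\sum\pi_ke^{-h_k},
\]
where the second limit is Proposition~\ref{prop:bergman}(iii) for $\eta=\xi$.

For $\lambda<m^2$, take $E_{m,\lambda}$ to be the span of the $e_k$ with $\lambda_k=\lambda$. Apply Lemma~\ref{lem:transfer} with $B=A(v)+2$ and
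\[
x_k=A(v)+\lambda_k/m+\min\{h_k,n+2\}.
\]
It gives $\limsup\sum\pi_k\min\{h_k,n+2\}\le0$. The function $\Psi(h)=e^{-h}-1+\min\{h,n+2\}$ is nonnegative, so
\[
\frac{\bW(v)}{\bW_y}\ge1+\limsup_m\sum\pi_k\Psi(h_k)\ge1 .
\]
With Lemma~\ref{lem:discrepancy}, this shows that $v_*$ is a minimizer, that $\bW(v_*)=\bW_y$, and that $a_*=A(v_*)$.

Suppose that $v$ is also a minimizer. Then $\sum\pi_k\Psi(h_k)\to0$. For $|h|\ge\varepsilon$ we have $\Psi(h)\ge c_\varepsilon(1+e^{-h})$. Hence, for all $\varepsilon,B>0$,
\begin{equation}\label{eq:few}
\#\bigl\{k:\ |h_k|\ge\varepsilon,\ \min\{\lambda_k,v_k\}\le Bm\bigr\}=o(m^n).
\end{equation}
Let $a$ and $b$ be the functions $\sd$ and $v-mA(v)$, in either order. Suppose that $b(s)-a(s)=\delta>0$ for some $s\in\cR_{m_0}$. Put $l=\lfloor m/(2m_0+2)\rfloor$ and $m'=m-lm_0$.

Fix a large $B$. By \eqref{eq:few} and Proposition~\ref{prop:bergman}(i), the basis vectors in degree $m'$ with $\lambda_k\le Bm'$ and $|h_k|<\varepsilon$ span a space $E$ of dimension at least $cm^n$. If $\varepsilon$ is small, then on $s^lE$ we have $a\le B'm$ and $b-a\ge l\delta-\varepsilon m\ge\varepsilon m$. By $(*)$, this contradicts \eqref{eq:few} in degree $m$. So $\sd=v-mA(v)$, and $v=v_*$.
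\end{proof}

If $\Phi$ is algebraic, then algebraic sections surject onto each $\cR_m/\mathfrak m^l\cR_m$. The same proof then applies to valuations of $\mathbb C(X)$, and $v_*$ restricts to the minimizer of \cite{HMQWZ}.

\subsection{The two degenerations}
We use \cite[Theorem~1.1]{HMQWZ}, and only in the last paragraph below. It states that the weighted volume of an algebraic klt Fano fibration germ has a unique minimizer. The induced degeneration is K-semistable and has a unique K-polystable special degeneration.

\begin{proof}[End of the proof of Theorem~\ref{thm:optimal}]
The ring $\gr_{v_*}\cR=\gr_\sd\cR$ is finitely generated by Proposition~\ref{prop:graded}. Lemma~\ref{lem:orbits}, applied to the Hilbert scheme of Section~\ref{sec:unique}, gives a flat $\mathbb C^*$-equivariant family of bigraded cones over $\mathbb A^1$. Its general fibre is $\Spec\gr_\sd\cR$, and its central fibre is $C(Z)$.

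Every nonempty closed subset of the total space which is stable under the gradings and $\mathbb C^*$ contains the vertex of $C(Z)$. Having rational Gorenstein singularities is an open condition in flat families \cite{Elkik}. So every fibre has this property, and a homogeneous lift of $\Omega$ generates the relative canonical sheaf.

Now take $\Proj$. Consider the locus over which the $\mathbb C^*$-action defined by $m$ is not free. It meets $Z$ in codimension at least two, and each of its components meets $Z$. So it has codimension at least two in $X_*$ as well. Contracting the lift of $\Omega$ with the Euler field therefore identifies $\mathcal O(1)$ with the relative anticanonical sheaf, compatibly with the weights $\lambda$. Thus $(X_*,\xi)$ is a klt polarized Fano fibration with anticanonical ring $\gr_\sd\cR$. The family is an equivariant special test configuration with central fibre $(Z,\xi)$.

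Let $v$ be an invariant valuation on $X_*$. Choose a homogeneous basis $(s_k)$ in degree $m$ which is compatible with $v$ and with the filtration of the test configuration. Its specializations $\bar s_k$ form a homogeneous basis on $Z$. By Proposition~\ref{prop:Kstable}(i), every finite partial sum of
\[
\frac1{(1+\varepsilon_m)m}\sum_k\pi_k\{\bar s_k=0\}
\]
is log canonical on $Z$. By inversion of adjunction and equivariance, the corresponding divisor is log canonical on $X_*$. Hence $S_m(v)\le(1+\varepsilon_m)A(v)$, which proves (ii).

Finally, the germ of $X_*$ over the vertex of its base is algebraic. Its minimizer is unique, and hence invariant. For invariant $v$, the last inequality and Jensen's inequality give $\bW(v)\ge\bW_y$. This value is attained by the valuation of $\xi$. So $(X_*,\xi)$ is its own semistable degeneration, and it has a unique K-polystable special degeneration. By Proposition~\ref{prop:Kstable}, this is $(Z,\xi)$, which proves (iii). The germ of $X$ along $F$ determines in turn $\cR$, $v_*$, $X_*$ and $(Z,\xi)$. By Corollary~\ref{cor:BM}, it determines $(Z,\omega_Z,f)$.
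\end{proof}

\end{document}
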